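# Analytic capacity is the strange term for the Dirac operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We homogenize the planar Dirac operator with infinite-mass boundary conditions outside an arbitrary system of holes. The holes act as a mass equal to $2\pi$ times their analytic capacity per unit area. We prove a norm resolvent estimate of sharp order with an absolute constant. No periodicity, separation or uniform regularity of the holes is assumed. We also give a necessary and sufficient condition for convergence, find the asymptotic band gap of graphene antidot lattices for every hole shape, and determine the spectral gap of every smooth planar domain up to absolute constants.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$, and let $B(x,r)$ be the closed disc. A closed set $K$ is *smooth* if $K=\{g\le0\}$ for a $C^\infty$ function $g$ having $0$ as a regular value. No constant below depends on $g$. Let $\Omega=\mathbb C\setminus K\neq\emptyset$, and let $n\in\mathbb C$ be the unit normal pointing out of $K$. Put
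$$D=-i\sigma\cdot\nabla=\begin{pmatrix}0&-2i\partial\\-2i\bar\partial&0\end{pmatrix},\qquad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The infinite-mass operator $D_\Omega$ acts as $D$ on those $\psi\in L^2(\Omega;\mathbb C^2)$ that are $H^1$ on bounded parts of $\Omega$ and satisfy $D\psi\in L^2$ and
$$\psi_2=-in\psi_1\quad\text{on }\partial K.$$
It is self-adjoint (§2). We write $R_\Omega(\lambda)=(D_\Omega-\lambda)^{-1}\oplus0$ on $L^2(\mathbb C;\mathbb C^2)$ and $\mathfrak g(\Omega)=\operatorname{dist}(0,\operatorname{spec}D_\Omega)$.

The problem is to describe $D_\Omega$ when $K$ consists of many small holes.

### Previous results

For the Dirichlet Laplacian, the holes produce a potential given by their harmonic capacity density. This is the "strange term" of Marchenko–Khruslov [MK] and Cioranescu–Murat [CM]; see [KP] for operator estimates.

For the Dirac operator the question arises from graphene antidot lattices. Pedersen et al. [P] proposed that the gap is proportional to $\sqrt{A_{\rm hole}}/A_{\rm cell}$, where $A$ denotes area. Brun, Thomsen and Pedersen [BTP, (A.8)] replaced the hole and the cell by discs of the same areas and obtained, non-rigorously,
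$$\mathfrak g\approx2\sqrt{\pi A_{\rm hole}}\,/A_{\rm cell}.\tag{1}$$

The rigorous results concern *weak* inclusions, for which mass times diameter is small.

- Barbaroux, Cornean and Stockmeyer [BCS] bounded the gap from below in that regime. They pointed to $D_\Omega$ as the model in which (1) should be studied.
- Khrabustovskyi and Lotoreichik [KL] proved norm resolvent convergence to the averaged mass for uniformly regular weak inclusions. They require the size $d$ and spacing $\varepsilon$ to satisfy $\varepsilon^2d^{-1}\sqrt{\log(\varepsilon/d)}\to0$.

The infinite-mass limit for fixed holes is treated in [BCLS]. I know of no earlier homogenization theorem for $D_\Omega$ and no proof of (1), even for circular holes.

For bounded simply connected domains, $\mathfrak g$ is bounded below in terms of area in [BFSV2], and sharply in the preprint [AQ]. For bounded domains of any connectivity, Duran [Du] gives upper and lower bounds involving the Dirichlet eigenvalue, the perimeter and a fourth-order Steklov eigenvalue.

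### New results

The analytic capacity of a compact set $E$ is
$$\gamma(E)=\sup\{|f'(\infty)|:\ f\text{ holomorphic off }E,\ |f|\le1\}.$$
Define
$$m_h(x)=\frac{2\pi\,\gamma(K\cap B(x,h))}{\pi h^2}.$$

**Theorem 1.** There is an absolute constant $C$ such that, for every smooth $K$ and all $h,\kappa>0$ with $\sup m_h\le\kappa\le1/(2h)$,
$$\big\|R_\Omega(i\kappa)-(D+m_h\sigma_3-i\kappa)^{-1}\big\|\le C\,h\sqrt{\log\frac1{\kappa h}}.$$
The order is sharp, even for periodic circular holes and even if $m_h\sigma_3$ is replaced by any other Hermitian potential bounded by $\kappa$.

**Theorem 2.** Let $K_\varepsilon$ be smooth sets with complements $\Omega_\varepsilon$, and let $V$ be a bounded measurable Hermitian matrix function. Then $R_{\Omega_\varepsilon}(i)\to(D+V-i)^{-1}$ in norm as $\varepsilon\to0$ if and only if $V=m\sigma_3$ with $m\ge0$ and
$$\lim_{h\to0}\ \limsup_{\varepsilon\to0}\ \sup_x\ \frac1{h^2}\Big|2\pi\gamma(K_\varepsilon\cap B(x,h))-\int_{B(x,h)}m\Big|=0.\tag{2}$$

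**Corollary 3 (antidot lattices).** Let $Y$ be a convex fundamental cell of a lattice $\Lambda$, and put $Y_j=\varepsilon(Y+j)$ for $j\in\Lambda$. Let $K=\bigcup S_j$, where the $S_j\subset Y_j$ are smooth compact sets with $\operatorname{dist}(S_j,\partial Y_j)\ge b\varepsilon$. Suppose that $\gamma(S_j)\le\kappa\varepsilon^2$ and $\kappa\varepsilon\le\frac12$. Let $m=2\pi\gamma(S_j)/|Y_j|$ on $Y_j$. Then
$$\|R_\Omega(i\kappa)-(D+m\sigma_3-i\kappa)^{-1}\|\le C_{Y,b}\,\varepsilon\sqrt{\log(1/\kappa\varepsilon)}.$$
If all $S_j$ have the same capacity $\gamma$ and $\delta=\gamma/\varepsilon\to0$, then
$$\mathfrak g(\Omega)=\frac{2\pi\gamma}{A_{\rm cell}}\Big(1+O\big(\delta\sqrt{|\log\delta|}\big)\Big).$$

This proves (1) for discs. Since $\gamma(E)\ge\sqrt{|E|/\pi}$, in general (1) is only an asymptotic lower bound. For an ellipse with semiaxes $p,q$, the true gap is larger by the factor $(p+q)/(2\sqrt{pq})$.

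**Theorem 4.** For every smooth $K$, with absolute implied constants,
$$\mathfrak g(\Omega)\asymp\sup_{r>0}\,\inf_x m_r(x),\qquad\operatorname{dist}(0,\operatorname{spec}_{\rm ess}D_\Omega)\asymp\sup_{r>0}\,\liminf_{x\to\infty}m_r(x).$$
In particular, the spectrum is discrete if and only if the last quantity is infinite.

These are Dirac analogues of the theorems of Maz'ya–Shubin [MS] and Molchanov [Mo].

### Method

The starting point is the key idea of [KL]: for operators that are not semibounded, estimate $\langle Hu,v\rangle-\langle u,D_\Omega v\rangle$ in the two graph norms. In [KL] this is done through a bound of the $H^1$ norm by the graph norm. No uniform bound of that kind is available here. We use instead:

- correctors built from the Szegő and Garabedian kernels, glued by a partition of unity as in [MK];
- the fact that analytic capacity is almost a measure at scales larger than itself (Lemma 7);
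- a Poincaré inequality that is uniform in the geometry (Lemma 9).

Hardy spaces were used for $D_\Omega$ earlier in [ABLO].

## 2. Tools

Functions on $\Omega$ are extended by zero. Their derivatives and traces are taken from inside $\Omega$. Arclength is $d\ell$, and area measure $dA$ is usually omitted. We write $\mu(\phi)=\int\phi\,d\mu$. Constants in $\lesssim$ are absolute unless stated otherwise.

**Green's formula.** We have $2\int_\Omega\bar\partial F=-\int_{\partial K}Fn\,d\ell$. Equivalently, the distributional $\bar\partial$-derivative of the zero extension of $F$ is
$$\bar\partial F\,dA+\tfrac12Fn\,d\ell.\tag{3}$$

Compactly supported elements are dense in $\operatorname{dom}D_\Omega$ in the graph norm, so $D_\Omega$ is symmetric. Let $v\in\operatorname{dom}D_\Omega^*$ and let $\zeta$ be a cutoff with small support. Then $\zeta v\in\operatorname{dom}D_{\Omega'}^*$ for a bounded smooth domain $\Omega'$ that agrees with $\Omega$ near $\operatorname{supp}\zeta$. The operator $D_{\Omega'}$ is self-adjoint [BFSV1]. Hence $v\in\operatorname{dom}D_\Omega$, and $D_\Omega$ is self-adjoint.

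Let $\psi\in\operatorname{dom}D_\Omega$ and let $\phi$ be a real cutoff. Green's formula for $i\phi\psi_1\bar\psi_2$ gives
$$\tfrac12\int_{\partial K}\phi|\psi|^2d\ell=\operatorname{Re}\langle\phi D\psi,\sigma_3\psi\rangle+\operatorname{Re}\int2i\psi_1\bar\psi_2\,\bar\partial\phi.\tag{4}$$
Letting $\phi\uparrow1$, we obtain
$$\|\psi\|^2_{L^2(\partial K)}\le2\|\psi\|\,\|D\psi\|.\tag{5}$$

**The form criterion.** Let $H=D+V$ on $H^1(\mathbb C;\mathbb C^2)$, with $V$ bounded and Hermitian, and put $T=R_\Omega(i)-(H-i)^{-1}$. As in [KL, Theorem 3.1], for $u\in H^1$ and $v\in\operatorname{dom}D_\Omega$,
$$\mathfrak s[u,v]:=\langle Hu,v\rangle-\langle u,D_\Omega v\rangle=\langle T(H-i)u,(D_\Omega+i)v\rangle.\tag{6}$$
Therefore
$$\|T\|\le\sup_{u,v}\frac{|\mathfrak s[u,v]|}{\|(H-i)u\|\,\|(D_\Omega+i)v\|}+\|1_K(H-i)^{-1}\|.\tag{7}$$
We need two further facts.

**(F1)** Suppose that $|m|,|m'|\le\kappa$ and $|\int(m-m')p|\le\delta\|p\|_{W^{1,1}}$ for all $p$. Then the resolvents at $i$ of $D+m\sigma_3$ and $D+m'\sigma_3$ differ by at most $C_\kappa\delta$. This follows from the same identity, because products of $H^1$ functions lie in $W^{1,1}$.

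**(F2)** Resolvent differences at $i$ and at $i\kappa$ have comparable norms, with constants depending on $\kappa$. Indeed, for two families satisfying the resolvent identity,
$$R(\lambda)-R'(\lambda)=\big(1+(\lambda-\lambda_0)R(\lambda)\big)\big(R(\lambda_0)-R'(\lambda_0)\big)\big(1+(\lambda-\lambda_0)R'(\lambda)\big).$$

**Potentials.** For a complex measure $\tau$ with total variation $\|\tau\|$, put $\mathcal C\tau=(\pi z)^{-1}*\tau$ and $\mathcal I\tau=|z|^{-1}*|\tau|$. The operator $\mathcal C$ inverts $\bar\partial$ on compactly supported distributions. Rearrangement, Chebyshev's inequality and the layer-cake formula give, in turn,
$$\int_E\mathcal I\tau\le2\|\tau\|\sqrt{\pi|E|},\qquad|\{\mathcal I\tau>t\}|\le\frac{4\pi\|\tau\|^2}{t^2},\qquad\int_{B(x,R)}\min\Big(\mathcal I\tau,\frac{\|\tau\|}\rho\Big)^2\lesssim\|\tau\|^2\log\Big(2+\frac R\rho\Big).\tag{8}$$

**Analytic capacity.** We use the following published results.

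**(A1)** [Gt] The capacity $\gamma$ is monotone, scales like length, and is continuous along decreasing sequences of compact sets. It is unchanged by filling in bounded complementary components. Also $\gamma(B(x,r))=r$ and $|E|\le\pi\gamma(E)^2$. For smooth $E$, $2\pi\gamma(E)$ is at most the perimeter.

**(A2)** (Tolsa [T]) We have $\gamma(E\cup E')\lesssim\gamma(E)+\gamma(E')$. Moreover, $\gamma(E)\lesssim\sup\nu(E)$, where the supremum is over positive measures $\nu$ on $E$ with $\|z^{-1}*\nu\|_{L^\infty(\mathbb C)}\le1$.

**(A3)** (Garabedian [Gb]; see [Be] for $C^\infty$ boundaries) Let $L$ be smooth and compact. On the unbounded component of $\mathbb C\setminus L$ there are holomorphic functions $w,f$, smooth up to the boundary, such that, with $s=fw$,
$$w(\infty)=1,\qquad|f|\le1,\qquad f=\gamma(L)/z+O(z^{-2}),\qquad\bar s=nw\ \text{ on the boundary}.$$
Explicitly, suppose $0\in\operatorname{int}L$, and let $\mathcal S,\mathcal L$ be the Szegő and Garabedian kernels of the image domain under $1/z$. Then $s=2\pi z^{-1}\mathcal S(1/z,0)$ and $w=2\pi z^{-1}\mathcal L(1/z,0)$.

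We set $w=f=s=0$ outside the unbounded component. For $L=\emptyset$ we set $w=1$ and $f=s=0$.

**Smooth truncation.** Given a smooth $K$, a closed disc $A$ and $\delta>0$, there is a smooth compact $L$ within distance $\delta$ of $A$ such that $K\cap A\subset L\subset K$.

To see this, take $g$ bounded. Take a smooth $\theta\ge0$ that has zero set $A$ and equals $1$ near infinity. Put $L=\{g+t\theta\le0\}$, where $t$ is a large regular value of $-g/\theta$ on $\{\theta>0\}$, which exists by Sard's theorem. By (A1), $\gamma(L)\to\gamma(K\cap A)$ as $\delta\to0$.

## 3. The corrector of a compact set

In this section $L$ is smooth and compact, with $\gamma(L)\le\rho$. Define
$$W=\begin{pmatrix}w&is\\-i\bar s&\bar w\end{pmatrix},\qquad\mu=|w|^2d\ell\ \text{ on }\partial L,\qquad U=\frac{\mathcal I\mu}{2\pi},\qquad F=\min(1,2U).$$
By (A3), **the columns of $W$ solve $D\psi=0$ off $L$ and satisfy the infinite-mass boundary condition.** On $\partial L$ we also have
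$$wsn=|w|^2=|s|^2,\qquad w^2n=\overline{s^2n}.\tag{9}$$
The residue at infinity gives $\|\mu\|=2\pi\gamma(L)$.

Primes will denote the corresponding objects for an arbitrary smooth compact $L'\subset L$. For $G\in\{w^2,s^2,f'w^2\}$ and $z\notin\partial L$, Cauchy's formula reads
$$G(z)=G(\infty)+\frac1{2\pi}\int_{\partial L}\frac{Gn\,d\ell(\xi)}{z-\xi}.\tag{10}$$
Hence $|w^2-1|$, $|s|^2$ and $|f'w^2|$ are at most $U$. Writing $f'=f'w^2+f'(1-w^2)$, we get
$$|w^2-1|\le U,\qquad|s|^2\le U,\qquad|f'|\le F.\tag{11}$$

Put $k_0=|z|^{-1}1_{|z|<1}$ and $k_1=(1+|z|)^{-2}$.

**Lemma 5.** Let $\rho=1$. There is a function $\Gamma\ge0$, depending only on $L$, such that $\|\Gamma\|_{L^{3/2}}\lesssim1$ and, for every smooth compact $L'\subset L$,
$$|w'^2-1|\le k_0*\mu'+\Gamma.$$

*Proof.* Write $1/z=q_0+q_1$, where $|q_0|\le k_0$ and $q_1$ is smooth with $|\nabla q_1|\lesssim k_1$. Insert this into (10) for $w'^2$. In the $q_1$ term, replace $w'^2n$ by $\overline{s'^2n}$ using (9), and apply the complex conjugate of Green's formula. This gives
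$$|w'^2-1|\le k_0*\mu'+C\,k_1*|s'|^2.$$

Fix $y$. Let $\mu_y$ be the restriction of $\mu$ to $B(y,2)$, and put $U_1(y)=\int(1+|y-\xi|)^{-1}d\mu(\xi)$. On $B(y,1)$ we have $F\lesssim\min(1,\mathcal I\mu_y)+U_1(y)$. By (8), for every $\xi$,
$$\int\frac{\min(1,\mathcal I\mu_y)^2}{|z-\xi|}\,dA(z)\lesssim\int_0^1t\,|\{\mathcal I\mu_y>t\}|^{1/2}dt\lesssim\|\mu_y\|.$$
Thus
$$\sup_\xi\int_{B(y,1)}\frac{F^2}{|z-\xi|}\,dA(z)\lesssim\beta(y):=\mu(B(y,2))+U_1(y)^2.$$
Since $|s'|^2\le F^2(1+U')$ and $\|\mu'\|\le2\pi$, it follows that $\int_{B(y,1)}|s'|^2\lesssim\beta(y)$. Consequently $k_1*|s'|^2\lesssim k_1*\beta$.

Minkowski's inequality gives $\|\beta\|_{L^{6/5}}\lesssim1$, and $k_1\in L^{6/5}$. By Young's inequality, $\Gamma=Ck_1*\beta$ has the required properties. ∎

**Lemma 6.** We have $\|w-1\|_{L^2(\mathbb C)}\lesssim\rho$. On any disc $B$ of radius $R$,
$$\|W-I\|_{L^1(B)}\lesssim\rho R,\qquad\|W-I\|_{L^2(B)}^2\lesssim\rho^2\log(2+R/\rho).$$

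*Proof.* Scale to $\rho=1$. We first show that $E=\{\operatorname{Re}w\le0\}$ has area $\lesssim1$.

The set $Z=L\cup\{\operatorname{Re}w^2\le0\}$ is compact. Choose a bounded open $O\supset L$ with $\gamma(\overline O)\le2$. Let $\nu\ge0$ be carried by $Z\setminus O$, with $|z^{-1}*\nu|\le1$ almost everywhere. By continuity this bound holds on $\partial L$. So (10) and Fubini's theorem give
$$\|\nu\|\le\operatorname{Re}\int(1-w^2)\,d\nu\le\|\mu\|/2\pi\le1.$$
By (A2), $\gamma(Z\setminus O)\lesssim1$, and then $\gamma(Z)\lesssim1$. On the unbounded component of $\mathbb C\setminus Z$, the function $\operatorname{Re}w$ never vanishes, so it is positive. Hence $|E|\lesssim1$ by (A1).

By (8) and (11), $\int_E|w-1|^2\le\int_E(4+2U)\lesssim1$. Off $E$ we have $|w+1|\ge\max(1,|w-1|)$. Therefore
$$|w-1|^2\le\min\big(|w^2-1|,|w^2-1|^2\big)\le|w^2-1|^{3/2}.$$
The integral of the right side is $\lesssim1$ by Lemma 5. This proves the first claim. The others follow from $|s|\le F+|w-1|$ and (8). ∎

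**Lemma 7.** There is a positive measure $\lambda$ with $\|\lambda\|\lesssim\rho$ such that, for every closed disc $A$,
$$|2\pi\gamma(L\cap A)-\mu(A)|\lesssim\int\exp\Big(-\frac{\operatorname{dist}(z,\partial A)}{4\pi e\rho}\Big)d\lambda(z).$$
In particular, $\mathcal E(x,r)=|2\pi\gamma(L\cap B(x,r))-\mu(B(x,r))|$ satisfies
$$\int_{\mathbb C}\mathcal E(x,r)\,dA(x)\lesssim\rho^2r\quad(r\ge\rho),\qquad\int_0^\infty\mathcal E(x,r)\,dr\lesssim\rho^2.\tag{12}$$

*Proof.* Scale to $\rho=1$. By smooth truncation, it suffices to bound $|\,\|\mu'\|-\mu(A)|$ when $L\cap A\subset L'\subset L$ and $L'$ lies within distance $1$ of $A$. Put
$$\Delta=F|w'^2-w^2|,\qquad\lambda_0=F(k_0*\mu+2\Gamma)\,dA,\qquad\lambda=\mu+\lambda_0.$$
By (8), $\|F\|_{L^3}\lesssim1$, so $\|\lambda\|\lesssim1$. By Lemma 5, $\Delta\,dA\le(k_0*\mu')\,dA+\lambda_0$.

Let $\phi\ge0$ be Lipschitz, with $\phi$ and $\nabla\phi$ decaying exponentially. Green's formula and (9) give
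$$\mu'(\phi)=-2\int f'w'^2\,\bar\partial\phi,\qquad\Big|2\int f'w^2\,\bar\partial\phi\Big|=\Big|\int_{\partial L}\phi f'w^2n\,d\ell\Big|\le\mu(\phi).$$
Since $|f'|\le F$, we obtain
$$\mu'(\phi)\le\mu(\phi)+\int|\nabla\phi|\,\Delta.\tag{13}$$
If $\phi$ vanishes outside $A$, then (13) also holds with $\mu$ and $\mu'$ exchanged. Indeed, $L$ and $L'$ coincide in $A$, so the same argument applies with $f$ in place of $f'$.

Apply (13) to $\omega=\exp(-\operatorname{dist}(\cdot,\partial A)/(4\pi e))$. We have $|\nabla\omega|\le\omega/(4\pi e)$ and $k_0*\omega\le2\pi e\,\omega$. Hence
$$\mu'(\omega)\le\mu(\omega)+\tfrac12\mu'(\omega)+\lambda_0(\omega).$$
It follows that $\mu'(\omega)\le2\lambda(\omega)$ and $\int\omega\Delta\lesssim\lambda(\omega)$.

Now take $\phi=\min(1,\operatorname{dist}(\cdot,\mathbb C\setminus A))$, for which $|\nabla\phi|\lesssim\omega$. The two versions of (13) give $|\mu'(\phi)-\mu(\phi)|\lesssim\lambda(\omega)$. Finally,
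$$0\le\|\mu'\|-\mu'(\phi)\lesssim\mu'(\omega),\qquad0\le\mu(A)-\mu(\phi)\lesssim\mu(\omega).$$
This proves the main bound, and (12) follows by Fubini's theorem. ∎

For scalar $\phi$, let $D\phi$ denote the matrix $-i\sigma\cdot\nabla\phi$.

**Lemma 8.** Let $\phi$ be real, Lipschitz and supported in a disc of radius $R$. Put $a=\int s^2\bar\partial\phi$. Then
$$\int(D\phi)W=\mu(\phi)\sigma_3-i\begin{pmatrix}0&a\\\bar a&0\end{pmatrix}+O\Big(\|\nabla\phi\|_\infty\,\rho^2\sqrt{\log(2+R/\rho)}\Big).$$

*Proof.* We have
$$(D\phi)W=\begin{pmatrix}-2\bar s\,\partial\phi&-2i\bar w\,\partial\phi\\-2iw\,\bar\partial\phi&2s\,\bar\partial\phi\end{pmatrix}.$$
Green's formula and (9) give $2\int ws\,\bar\partial\phi=-\mu(\phi)$ and $\int w^2\bar\partial\phi=\bar a$. Substitute $s=ws-(w-1)s$ and $2w=1+w^2-(w-1)^2$, and apply Lemma 6. ∎

## 4. The estimate in Theorem 1

Scale to $\kappa=1$. Put $\eta=h\sqrt{\log(1/h)}$ and $H=D+m_h\sigma_3$. We may assume that $h$ is small, since the resolvent difference has norm at most $2$.

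Tile the plane by squares $Q_j$ with side $h$ and centres $x_j$. Write $B_j^r=B(x_j,rh)$ and
$$\phi_j(z)=\frac{|Q_j\cap B(z,h)|}{\pi h^2}.$$
Then $\sum\phi_j=1$, $\operatorname{supp}\phi_j\subset B_j^2$ and $|\nabla\phi_j|\lesssim1/h$.

Choose smooth compact sets $L_j$ with $K\cap B_j^{10}\subset L_j\subset K\cap B_j^{11}$. By (A2), $\gamma(L_j)\lesssim h^2$. Lemma 6 gives
$$\|w_j-1\|_{L^2}\lesssim h^2,\qquad\|W_j-I\|_{L^1(B_j^{10})}\lesssim h^3,\qquad\|W_j-I\|_{L^2(B_j^{10})}\lesssim h\eta.\tag{14}$$
The first bound in (12) gives
$$\int_{Q_j}m_h=\mu_j(\phi_j)+O(h^3).\tag{15}$$

### Step 1. A uniform Poincaré inequality

For a scalar function $u$ that is $H^1$ on $\Omega$ near $B_j^4$, put
$$N_j(u)=\|u\|_{L^2(B_j^4)}+\|\bar\partial u\|_{L^2(\Omega\cap B_j^4)}+\|u\|_{L^2(\partial K\cap B_j^4)}.$$

**Lemma 9.** There is a function $G_j$, holomorphic near $B_j^2$, such that
$$\|u-G_j\|_{L^2(B_j^2)}\lesssim\eta N_j(u),\qquad\sup_{B_j^2}|G_j|\lesssim h^{-2}\|uw_j\|_{L^1(B_j^4)}.$$

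*Proof.* Drop the index $j$. Let $\zeta$ be a standard cutoff equal to $1$ on $B^3$ and supported inside $B^4$. Put $G=\mathcal C(uw\,\bar\partial\zeta)$. The second estimate is immediate.

The norms of $w$ in $L^2(B^4)$ and in $L^2(\partial L)$ are $\lesssim h$. Hence $|G|\lesssim N/h$ on $B^2$. By (3), on $B^2$,
$$uw-G=\mathcal C\tau,\qquad\tau=\zeta w\,\bar\partial u\,dA+\tfrac12\zeta uwn\,d\ell,\qquad\|\tau\|\lesssim hN.$$

Let $E\subset B^2$ be the set where $|w|<\frac12$ or $\mathcal I\tau>\|\tau\|/h^2$. By (14) and (8), $|E|\lesssim h^4$. Off $E$ we have $|u-G|\le2|\mathcal C\tau|+2|G||w-1|$. So (8) and (14) give
$$\|u-G\|_{L^2(B^2\setminus E)}\lesssim\eta N.$$

On $E$ we have $\|G\|_{L^2(E)}\lesssim hN$. To bound $u$ there, apply (3) to $\zeta u^2$. On $B^2$ this gives $u^2=\mathcal C(u^2\bar\partial\zeta)+\mathcal C\tilde\tau$ with $\|\tilde\tau\|\lesssim N^2$. By (8),
$$\int_E|u|^2\lesssim h^{-2}N^2|E|+N^2|E|^{1/2}\lesssim h^2N^2.\qquad∎$$

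Let $v\in\operatorname{dom}D_\Omega$, and put $\|v\|_*=\|(D_\Omega+i)v\|$. Apply the lemma to $u=v_1$ and to $u=\bar v_2$. By (5), $\sum_jN_j(u)^2\lesssim\|v\|_*^2$. The function $\tilde u=\sum\phi_jG_j$ satisfies $\bar\partial\tilde u=\sum(G_j-u)\bar\partial\phi_j$. Also $\|\nabla\tilde u\|=2\|\bar\partial\tilde u\|$ by Plancherel's theorem. Therefore
$$\|u-\tilde u\|+h\|\nabla\tilde u\|\lesssim\eta\|v\|_*.$$

Let $S$ be convolution with a standard radial mollifier of radius $h$, and write $g_h=S^2g$. The last estimate implies
$$\|v-v_h\|+h\|\nabla Sv\|\lesssim\eta\|v\|_*.\tag{16}$$
We shall also use the following consequence of the Cauchy–Schwarz inequality:
$$\sum_jh^2\sup_{B_j^2}|Sg|^2\lesssim\|g\|^2.\tag{17}$$

### Step 2. Neighbouring correctors are close

We claim that
$$\|W_l-W_j\|_{L^2(B_j^2)}\lesssim h^2\quad\text{whenever }B_l^2\cap B_j^2\ne\emptyset.\tag{18}$$
Near $B_j^5$, the columns of $W_l-W_j$ solve $D\psi=0$ in $\Omega$ and satisfy the boundary condition. Multiply them by a cutoff and apply (5) and (14). This gives $N_j(u)\lesssim h^{1/2}\eta$ for $u=w_l-w_j$ and for $u=s_l-s_j$.

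By (14), $\|uw_j\|_{L^1(B_j^4)}\lesssim h^3$. Lemma 9 now yields $\|u\|_{L^2(B_j^2)}\lesssim h^2+h^{1/2}\eta^2\lesssim h^2$, as claimed.

Define
$$\mathcal W=\sum_j\phi_jW_j,\qquad M=\sum_j(D\phi_j)W_j.$$
Since $\sum_lD\phi_l=0$, we have $M=\sum_l(D\phi_l)(W_l-W_j)$ for each $j$. So (14) and (18) give
$$\|\mathcal W-I\|_{L^2(Q_j)}\lesssim h\eta,\qquad\|M\|_{L^2(Q_j)}\lesssim h.\tag{19}$$

### Step 3. The matrix $M$ is weakly close to $m_h\sigma_3$

Let $p$ be a scalar $C^1$ function such that $P_j=\sup_{B_j^2}|p|$ and $P_j'=\sup_{B_j^2}|\nabla p|$ are summable. We claim that
$$\Big|\int(M-m_h\sigma_3)p\Big|\lesssim\sum_jh^2(\eta P_j+hP_j').\tag{20}$$

Write $M=\sum M_j$ with $M_j=(D\phi_j)(W_j-I)$. Then $\|M_j\|_{L^1}\lesssim h^2$. Replacing $p$ by $p(x_j)$ in $\int M_jp$ and in $\int_{Q_j}m_hp$ therefore costs $O(h^3P_j')$. By Lemma 8 and (15),
$$\int M_j-\sigma_3\int_{Q_j}m_h=-i\begin{pmatrix}0&a_j\\\bar a_j&0\end{pmatrix}+O(h^2\eta),\qquad a_j=\int s_j^2\,\bar\partial\phi_j.$$

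It remains to bound $\sum p(x_j)a_j$; the sum with $\bar a_j$ is handled by using $\bar p$. Since $\|s_j\|^2_{L^2(B_j^2)}\lesssim h^2\eta^2\lesssim h^3$,
$$\sum_jp(x_j)a_j=\int p\sum_ls_l^2\,\bar\partial\phi_l+O\Big(\sum_jh^3P_j'\Big).$$
On $Q_j$ the inner sum equals $\sum_l(s_l-s_j)(s_l+s_j)\bar\partial\phi_l$. By (14) and (18), its $L^1(Q_j)$ norm is $\lesssim h^2\cdot h\eta\cdot h^{-1}=h^2\eta$. This proves (20).

### Step 4. The form estimate

For $u\in H^1(\mathbb C;\mathbb C^2)$, put $Ju=\mathcal Wu_h$. This function vanishes on $K$ and satisfies the boundary condition. Moreover,
$$D(Ju)=Mu_h-i\sum_{k=1}^2\sigma_k\mathcal W\,\partial_ku_h.$$
By (17) and (19), $Ju\in\operatorname{dom}D_\Omega$ and
$$\|1_Ku\|\le\|Ju-u\|\lesssim\eta\|u\|_{H^1}.\tag{21}$$
Since $D_\Omega$ is symmetric, $\mathfrak s[u,v]=\langle Ju-u,D_\Omega v\rangle+\langle Hu-D_\Omega Ju,v\rangle$. Expanding the last term gives
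$$\begin{aligned}\mathfrak s[u,v]={}&\langle Ju-u,D_\Omega v\rangle+\langle Du,v-v_h\rangle+\langle m_h\sigma_3(u-u_h),v\rangle\\&+\sum_k\langle i\sigma_k(\mathcal W-I)\partial_ku_h,v\rangle+\langle(m_h\sigma_3-M)u_h,v-v_h\rangle\\&+\langle(m_h\sigma_3-M)u_h,v_h\rangle.\end{aligned}$$
The first five terms are $\lesssim\eta\|u\|_{H^1}\|v\|_*$, by (16), (17), (19), (21) and $\|u-u_h\|\lesssim h\|\nabla u\|$.

For the last term, apply (20) to the products of components of $u_h$ and $\overline{v_h}$. By (17) and (16), it is at most a constant times
$$\eta\|u\|\|v\|+h\|\nabla u\|\|v\|+h\|u\|\|\nabla Sv\|\lesssim\eta\|u\|_{H^1}\|v\|_*.$$
Finally, $\|u\|_{H^1}\lesssim\|(H-i)u\|$ because $0\le m_h\le1$. So (7) and (21) give the estimate of Theorem 1. ∎

## 5. Sharpness and lattices

**Sharpness in Theorem 1.** By scaling, take $\kappa=1$. Let $K$ be the union of the discs of radius $d=h^2/20$ centred at the points $x_j\in h\mathbb Z^2$. Each $B(x,h)$ meets at most nine of them, so $m_h\le1$ by (A1).

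Let $V$ be Hermitian with $|V|\le1$, and let $T$ be as in §2. We show that $\|T\|\gtrsim\eta$ for small $h$. We may assume that $\|T\|\le\eta$.

Fix $u=(u_1,0)$ with $0\ne u_1\in C_c^\infty$, and put $\psi=R_\Omega(i)(D+V-i)u$. Then $\|\psi-u\|\lesssim\|T\|$ and $\|D\psi\|\lesssim1$.

On the annulus $A_j=\{d<|z-x_j|<h/2\}$, let $\alpha_j(r)$ and $\beta_j(r)$ be the circular means of $\psi_1$ and $e^{-i\theta}\psi_2$. The boundary condition gives $\beta_j(d)=-i\alpha_j(d)$. The circular means of $2e^{-i\theta}\bar\partial\psi_1$ and $2\partial\psi_2$ are $\alpha_j'$ and $(r\beta_j)'/r$. Hence, with $\delta_j=\|D\psi\|_{L^2(A_j)}$,
$$|\alpha_j(r)-\alpha_j(d)|\lesssim\delta_j\sqrt{\log(1/h)},\qquad\Big|\beta_j(r)-\frac dr\beta_j(d)\Big|\lesssim\delta_j.$$

Put $X^2=\sum h^2|\alpha_j(d)|^2$. Taking circular means is an $L^2$ contraction, and $\psi_1\to u_1$ as $h\to0$. So $\sum\|\alpha_j\|^2_{L^2(A_j)}\to\frac\pi4\|u_1\|^2$, and the first inequality gives $X\gtrsim1$. The second then gives
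$$\|T\|\gtrsim\|\psi_2\|\ge c\,\frac dh\,X\sqrt{\log\frac h{2d}}-Ch\gtrsim\eta.\qquad∎$$

**Proof of Corollary 3.** Here constants may depend on $Y$ and $b$. Scale to $\kappa=1$, assume that $\varepsilon$ is small, and take $h=b\varepsilon/2$.

The disc $B(x,h)$ meets $S_j$ only if $x$ is interior to $Y_j$. Hence $m_h\le8/b^2$. By (12) with $L=S_j$ and $\rho=\varepsilon^2$,
$$\int_{Y_j}m_h=2\pi\gamma(S_j)+O(\varepsilon^3)=\int_{Y_j}m+O(\varepsilon^3).$$
The $L^1$ Poincaré inequality on the cells gives $|\int(m_h-m)p|\lesssim\varepsilon\|p\|_{W^{1,1}}$. Theorem 1, (F2) and (F1) now give the resolvent bound.

For the gap, take $\kappa=\gamma/\varepsilon^2$, so that $m=2\pi\kappa/|Y|$ is constant. The two resolvents have norms $(\kappa^2+\mathfrak g^2)^{-1/2}$ and $(\kappa^2+m^2)^{-1/2}$. These differ by $O(\kappa^{-1}\delta\sqrt{|\log\delta|})$, which gives the asymptotic formula. ∎

## 6. Proof of Theorem 4

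Let $\psi\in\operatorname{dom}D_\Omega$, and let $g$ be $\psi_1^2$ or $\bar\psi_2^{\,2}$. By (3), the distributional $\bar\partial$-derivative of $g$ is a measure $\tau$ with
$$|\tau|\le|\psi||D\psi|\,dA+\tfrac14|\psi|^2d\ell.\tag{22}$$
Put $\gamma_{x,r}=\gamma(K\cap B(x,r))$. We claim that, for every constant $c$,
$$\gamma_{x,r}|c|\lesssim|\tau|(B(x,4r))+\gamma_{x,r}\,r^{-2}\|g-c\|_{L^1(B(x,4r))}.\tag{23}$$

Take a smooth $L$ with $K\cap B(x,r)\subset L\subset K\cap B(x,2r)$, and let $f$ be its function from (A3). Let $\zeta$ be a cutoff equal to $1$ on $B(x,3r)$ and supported in $B(x,4r)$. Green's formula gives
$$\int f\,\bar\partial\zeta=-\pi\gamma(L),\qquad\int fg\,\bar\partial\zeta=-\int\zeta f\,d\tau.$$
By (11), $|f|\le2\gamma(L)/r$ on $\operatorname{supp}\nabla\zeta$. Subtract $c$ times the first identity from the second, and let $\gamma(L)\to\gamma_{x,r}$. This proves (23).

**Lower bound for $\mathfrak g$.** Suppose that $\gamma_{x,r}\ge a>0$ for all $x$. Then $a\le r$. Let $\psi$ have compact support, so that $g=\mathcal C\tau$.

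Let $\chi_R$ be a standard radial mollifier of radius $R$, and put $g_R=g*\chi_R$. The kernel $z^{-1}-z^{-1}*\chi_R$ is bounded in modulus by $|z|^{-1}1_{|z|\le R}$. Thus
$$\|g-g_R\|_{L^1}\lesssim R\|\tau\|,\qquad\|\nabla g_R\|_{L^1}\lesssim\|g\|_{L^1}/R.$$
Use (23) with $c=g_R(x)$, divide by $\gamma_{x,r}$, and integrate over $x\in\operatorname{supp}g_R$. We get
$$\|g_R\|_{L^1}\lesssim\frac{r^2}a\|\tau\|+\|g-g_R\|_{L^1}+r\|\nabla g_R\|_{L^1}.$$
Therefore
$$\|g\|_{L^1}\le C\Big(\frac{r^2}a+R\Big)\|\tau\|+\frac{Cr}R\|g\|_{L^1}.$$
Choose $R=2Cr$. By (22) and (5), $\|\tau\|\lesssim\|\psi\|\|D\psi\|$. Adding the estimates for the two components gives
$$\|D\psi\|\gtrsim ar^{-2}\|\psi\|.\tag{24}$$
Hence $\mathfrak g\gtrsim\inf_xm_r(x)$ for every $r$.

**Upper bound for $\mathfrak g$.** Let $E>\sup_r\inf_xm_r(x)$, and put $r=1/(4E)$. Then $\gamma_{x,r}<r/8$ for some $x$. Take a smooth compact $L$ with $K\cap B(x,r)\subset L\subset K$ and $\gamma(L)\le r/8$.

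Put $\psi=\zeta\,(w,-i\bar s)$, where $\zeta$ is a cutoff equal to $1$ on $B(x,r/2)$ and supported inside $B(x,r)$. Then $\psi\in\operatorname{dom}D_\Omega$. By (8) and (11),
$$\|\psi\|^2\ge\int_{B(x,r/2)}(1-U)\ge\frac{\pi r^2}8,\qquad\|D\psi\|^2\lesssim r^{-2}\int_{B(x,r)}(1+2U)\lesssim1.$$
So $\mathfrak g\lesssim E$.

**Essential spectrum.** If $E>\sup_r\liminf_{x\to\infty}m_r(x)$, the last construction gives infinitely many test functions with disjoint supports. By the min-max principle for $D_\Omega^2$, there is essential spectrum in $[-CE,CE]$.

Conversely, suppose that $\gamma_{x,r}\ge a$ for all large $|x|$. Then (24) holds for all $\psi$ supported outside a large disc. Multiplication by a cutoff is compact from $\operatorname{dom}D_\Omega$ to $L^2$, by the closed graph theorem and Rellich's theorem. So any singular Weyl sequence can be cut off to vanish on that disc. Hence every point of the essential spectrum has modulus $\gtrsim a/r^2$. ∎

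## 7. Proof of Theorem 2

**Sufficiency.** Let $\bar m_h(x)$ be the mean of $m$ over $B(x,h)$, and let $m_h^\varepsilon$ be the density associated with $K_\varepsilon$. By (2),
$$\lim_{h\to0}\limsup_{\varepsilon\to0}\|m_h^\varepsilon-\bar m_h\|_\infty=0.$$
So Theorem 1 applies with $\kappa=1+\|m\|_\infty$, once $h$ and then $\varepsilon$ are small. Also $|\int(m-\bar m_h)p|\le h\|m\|_\infty\|\nabla p\|_{L^1}$. Apply (F2) and (F1), let $\varepsilon\to0$, and then let $h\to0$.

**Necessity.** Put $H=D+V$. Constants may now depend on $\|V\|_\infty$. Each $o(1)$ refers to $\varepsilon\to0$ with all radii fixed, and is uniform in $x$. Let $\theta_x$ be the translates of a fixed cutoff, with $\theta_x=1$ on $B(x,1)$.

*Step 1: the capacity density is bounded.* Put $u=(\theta_x,0)$ and $\psi=R_{\Omega_\varepsilon}(i)(H-i)u$. Then $\|\psi-u\|=o(1)$, and $|D\psi|\lesssim1+|\psi|$ on $B(x,1)$. In particular, $\psi_1^2\to1$ and $\psi_1\bar\psi_2\to0$ in $L^1(B(x,1))$.

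Take $g=\psi_1^2$ and $r\le1/5$. By (4) and (22), $|\tau|(B(x,4r))\lesssim r^2+o(1)$. So (23) with $c=1$ gives
$$\gamma(K_\varepsilon\cap B(x,r))\lesssim r^2+o(1).$$

*Step 2: identification of the limit.* Fix a small $h$, and choose a smooth $L$ with
$$K_\varepsilon\cap B(x,2h)\subset L\subset K_\varepsilon\cap B(x,3h).$$
By Step 1, $\gamma(L)\le\rho:=Ch^2$ for small $\varepsilon$.

Put $t=h^{3/2}$. Let $\phi_-$ and $\phi_+$ be the averages of $1_{B(x,r)}$ over $r\in[h-t,h]$ and $r\in[h,h+t]$, respectively. By monotonicity of $\gamma$ and the second bound in (12),
$$\mu(\phi_-)-C\rho^2/t\ \le\ 2\pi\gamma(K_\varepsilon\cap B(x,h))\ \le\ \mu(\phi_+)+C\rho^2/t.\tag{25}$$

Apply (6) with $u=\theta_x\xi$ and $v=\phi_\pm W\xi'$, where $\xi,\xi'\in\mathbb C^2$. By Lemma 6, their graph norms are bounded uniformly in $\varepsilon$ and $x$. We obtain
$$\int(D\phi_\pm)W=\int\phi_\pm VW+o(1).$$
By Lemmas 6 and 8, this becomes
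$$\mu(\phi_\pm)\sigma_3=\int_{B(x,h)}V+O\big(ht+h\rho+\rho^2t^{-1}|\log h|\big)+o(1).$$
Together with (25), this gives
$$\limsup_{\varepsilon\to0}\ \sup_x\Big|2\pi\gamma(K_\varepsilon\cap B(x,h))\,\sigma_3-\int_{B(x,h)}V\Big|\lesssim h^{5/2}|\log h|.$$
Divide by $\pi h^2$ and let $h\to0$. At every Lebesgue point, $V$ is a nonnegative multiple of $\sigma_3$, and (2) follows. ∎
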